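\documentclass[10pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cR{\mathcal{R}}
\def\hR{\widehat{\mathcal{R}}}
\def\cP{\mathcal{P}}
\def\cO{\mathcal{O}}
\def\Zq{\mathbb{Z}[q^{\pm1}]}
\def\Hab{\widehat{\mathbb{Z}[q]}}
\def\br{\mathbf{r}}
\def\tr{\mathrm{tr}}
\def\Tr{\mathrm{Tr}}
\def\ch{\mathrm{ch}}
\def\Fr{\mathrm{Fr}}

\begin{document}

\title[A two-variable invariant of integral homology spheres]
{The Markov trace and a two-variable invariant\\ of integral homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

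\begin{abstract}
In this article, we use the Markov trace on the Iwahori--Hecke algebras of type $A$, with both parameters generic, to construct an invariant of integral homology $3$-spheres and of links in them. It satisfies the HOMFLYPT skein relation, and it specialises to the ${\rm SU}(N)$ Witten--Reshetikhin--Turaev invariant for every rank and every level. It therefore interpolates the unified $\mathfrak{sl}_N$ invariants of Habiro and L\^e. This proves a conjecture of Habiro, after a necessary enlargement of the coefficient ring. The invariant is the value at infinity of a generating series built from Schur elements. Finally, we show that the value of the unified $\mathfrak{sl}_N$ invariant at a root of unity of order $r$ depends only on $N$ modulo $r$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec-intro}

Ocneanu's Markov trace on the Iwahori--Hecke algebras of type $A$ produces the two-variable HOMFLYPT polynomial of links in $S^3$ \cite{Jo}. This construction has been extended to links in the solid torus by Lambropoulou \cite{La}, and to framed links by Juyumaya and Lambropoulou \cite{Ju,JuLa}. Chlouveraki and Poulain d'Andecy \cite{ChPo} combined the two extensions, and they expressed the weights of the trace with zero parameters through Schur elements.

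Both extensions point towards $3$-manifolds. Every closed oriented $3$-manifold is obtained by surgery on the closure of a framed braid \cite{KoSm}, and surgery is a regluing of solid tori. One would like a HOMFLYPT invariant for the resulting manifolds and for the links inside them. Link invariants that obey the skein relation were found in lens spaces by Cornwell \cite{Co} (see \cite{DLP} for the approach by Markov traces) and, as formal power series, in many rational homology spheres by Kalfagianni and Lin \cite{KaLi}. They are normalised by arbitrary initial values, so they do not attach an invariant to the manifold itself.

The Markov trace does yield invariants of manifolds once its two parameters $q$ and $a$ are specialised to $q=e^{2\pi i/r}$ and $a=q^N$, with $r>N$. These are the ${\rm SU}(N)$ invariants $\tau_{N,r}$ of level $r-N$ of Witten and Reshetikhin--Turaev \cite{Wi,ReTu,TuWe,Bl}. For an integral homology sphere $M$, Habiro \cite{Ha2} removed the specialisation of $q$ when $N=2$. He showed that the numbers $\tau_{2,r}(M)$ are the values of a single element of the ring
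\[
\Hab:=\varprojlim_k\ \Zq/(q)_k\,,\qquad (q)_k:=(1-q)(1-q^2)\cdots(1-q^k).
\]
Habiro and L\^e \cite{HaLe} did the same for each simple Lie algebra, which gives an element $J^N_M\in\Hab$ for each $N$. Beliakova and Gorsky \cite{BeGo} found a formula for $J_M^N$ when $M$ is a surgery on a knot.

The parameter $a$ has remained specialised. Habiro conjectured that all the $J^N_M$ are the values at $a=q^N$ of one invariant \cite[Section 7]{Oh}. There is evidence for this at $q=1$, where the Taylor coefficients of $J_M^N$ are polynomials in $N$ because they come from the Le--Murakami--Ohtsuki invariant \cite{LMO,KLO}. Further evidence is the level--rank duality of Kohno and Takata \cite{KoTa}.

In this paper, we construct such an invariant. Let $\cR$ be the ring of those elements of $\Q(q)[a^{\pm1}]$ whose values at $a=q^N$ lie in $\Zq$ for all $N\geq1$, and let $\hR:=\varprojlim\cR/(q)_k\cR$. Our main result is Theorem \ref{thm-main}: \emph{for every integral homology sphere $M$, there is a unique $J_M(a,q)\in\hR$ such that}
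\[
J_M(q^N,q)\big|_{q=e^{2\pi i/r}}=\tau_{N,r}(M)\qquad\text{\emph{for all} } r>N\geq1 .
\]
The same holds for links in $M$, and the resulting link invariant satisfies the HOMFLYPT skein relation. The ring $\cR$ contains the Gaussian binomial coefficients in $N$. The smaller ring proposed in \cite{Oh} does not contain them, and the Casson invariant shows that it is too small (Remark \ref{rem-ring}).

In Section \ref{sec-col}, we describe the ring $\hR$ and recall how the Markov trace gives invariants of coloured links in $S^3$ and in the solid torus. In Section \ref{sec-omega}, we collect the weights of the Markov trace with zero parameter into a series $\Omega(t)$. Up to normalisation, this is a specialisation of the Ooguri--Vafa series \cite{OoVa}, and it also occurs in the work of Ekholm and Shende \cite{EkSh}. We observe that a meridian coloured by $\Omega(t)$ acts by a rational function of $t$ whose value at $t=\infty$ is the full twist. We then bound its denominator modulo $(q)_k$, independently of $N$. The bound uses the order of vanishing of quantum dimensions, a quantity studied in \cite{HeWe}.

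The coefficients of $\Omega(t)$ have poles at all roots of unity. In Section \ref{sec-int}, we prove that these poles cancel on links with vanishing linking numbers. The proof starts from the transparency of power sums at roots of unity, known from work of Bonahon, Wong and Higgins \cite{BoWo,BoHi}. It ends with a count of half powers of the deformation parameter, in the spirit of the core subalgebras of \cite{HaLe}.

In Section \ref{sec-inv}, we colour a surgery link by $\Omega(t)^{\pm1}$ and define $J_M$ as the value at $t=\infty$. We do not rely on the results of \cite{Ha2,HaLe}, so we also obtain a new proof of the existence of $J_M^N$.

Finally, in Section \ref{sec-rank}, we study the dependence on $N$. At a root of unity of any order $r$, the Taylor coefficients of $J^N_M$ are polynomials in $N$ on each class modulo $r$, and the constant term depends only on the class. This determines $J_M^N$ at the roots of unity of order $r\leq N$, where there is no ${\rm SU}(N)$ theory of positive level.

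\subsection*{Notation}
Let $v$ and $\alpha$ be indeterminates, and set $q:=v^2$ and $a:=\alpha^2$ (our $v$ is the $q$ of \cite{ChPo}). For $N\in\Z$, we write $f|_N$ for the value of $f$ at $\alpha=v^N$. We denote by $\Lambda$ the ring of symmetric functions over $\Z$, and by $p_k$, $e_k$ and $s_\lambda$ the power sums, the elementary functions and the Schur functions. Manifolds and links are oriented, and $|W|$ is the number of components of a link $W$. A \emph{homology sphere} is a closed $3$-manifold with the integral homology of $S^3$.

\section{The Markov trace and coloured links}\label{sec-col}

\subsection{The ring of coefficients}
We set
\[
\cR:=\{f\in\Q(q)[a^{\pm1}]\ :\ f|_N\in\Zq\text{ for all }N\geq1\},\qquad \hR:=\varprojlim_k\ \cR/(q)_k\cR\,.
\]
The ring $\cR$ is a localisation of the ring of quantum integer-valued polynomials \cite{HaHo}. Let
\[
B_j:=\prod_{i=1}^j\frac{1-aq^{-i}}{1-q^i}\qquad(j\geq0).
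\]
Then $B_j|_N$ is a Gaussian binomial coefficient. It lies in $\Zq$ for all $N\in\Z$, it vanishes for $1\leq N\leq j$, and it equals $1$ for $N=j+1$. So the $B_j$ form a $\Zq$-basis of $\cR\cap\Q(q)[a]$, and $\cR$ is obtained from this ring by inverting $a$.

It follows that $f\mapsto f|_N$ defines a homomorphism $\hR\to\Hab$ for every $N\in\Z$. It also follows that $(a,q)\mapsto(a^{-1},q^{-1})$ and $(a,q)\mapsto(a,q^{-1})$ define automorphisms of $\hR$.

The polynomial $(q)_k$ has leading coefficient $\pm1$, and it vanishes to order $\lfloor k/r\rfloor$ at a root of unity of order $r$. Hence divisibility by $(q)_k$ in $\Zq$ is detected by orders of vanishing, and an element of $\Hab$ is determined by its Taylor series at the roots of unity. Part (b) of the next lemma is a special case of results of Habiro \cite{Ha1}.

\begin{lem}\label{lem-ring}
\begin{enumerate}[(a)]
\item Let $f\in\Q(v)[\alpha^{\pm1}]$ and $k\geq0$. If $f|_N\in(q)_k\Zq$ for all $N\geq1$, then $f\in(q)_k\cR$.
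\item An element of $\Hab$ that vanishes at $e^{2\pi i/r}$ for all large $r$ is zero.
\item If $f\in\hR$ and $f|_N$ vanishes at $e^{2\pi i/r}$ for all $r>N\geq1$, then $f=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The element $f(\alpha,v)-f(\alpha,-v)$ vanishes at $\alpha=v^N$ for all even $N\geq2$, and $f(\alpha,v)-f(-\alpha,-v)$ does so for all odd $N\geq1$. Both are therefore zero, so $f\in\Q(q)[a^{\pm1}]$. Now $f/(q)_k\in\cR$ by definition.

(b) By Galois conjugation, the element vanishes at all roots of unity of large order. Suppose that its Taylor series at a root of unity $\zeta$ starts with $c\,(q-\zeta)^n$, where $c\in\Z[\zeta]$ is non-zero. Let $\xi$ have large prime order $p$. For large $k$, a representative modulo $(q)_k$ vanishes at $\zeta\xi$ and has the form $(q-\zeta)^n\bigl(c+(q-\zeta)g(q)\bigr)$, with $g\in\Z[\zeta][q]$. So $\xi-1$ divides $c$. Thus all large primes divide the norm of $c$, which is impossible.

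(c) By (b), we have $f|_N=0$ for all $N\geq1$. By (a), $f$ is zero modulo every $(q)_k$.
\end{proof}

\subsection{Coloured links}
Let ${\rm H}_n$ be the Iwahori--Hecke algebra of $\mathfrak{S}_n$ over $\Q(v)$, with quadratic relation $g_i^2=1+(v-v^{-1})g_i$. Set $\delta:=(\alpha-\alpha^{-1})/(v-v^{-1})$, and let $\tr$ be the Markov trace with parameter $z=\alpha/\delta$. The formula $[\widehat\beta\,]:=\delta^n\,\tr(\beta)$, for a braid $\beta$ on $n$ strands, defines an invariant of framed links in $S^3$. It satisfies
\begin{equation}\label{skein}
[D_+]-[D_-]=(v-v^{-1})[D_0].
\end{equation}
It is multiplied by $\alpha$ when we add a positive curl, and by $\delta$ when we add a distant unknot.

For $b\in{\rm H}_n$, set $\ch(b):=\sum_{\lambda\vdash n}\chi^\lambda(b)s_\lambda$, where the $\chi^\lambda$ are the irreducible characters of ${\rm H}_n$ and $\chi^{(n)}(g_i)=v$. The map $\ch$ identifies ${\rm H}_n/[{\rm H}_n,{\rm H}_n]$ with the space of symmetric functions of degree $n$.

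Let $L=L_1\cup\dots\cup L_m$ be a framed link, and let $f_i=\ch(b_i)$ have degree $n_i$. Replace $L_i$ by $n_i$ parallel strands and insert $b_i$ in them. We denote by $\langle L;f_1,\dots,f_m\rangle$ the value of $[\,\cdot\,]$ on the result, \emph{multiplied by} $(\alpha/v)^{n_1+\dots+n_m}$. We extend this definition multilinearly over $\Q(v)[\alpha^{\pm1}]$, and we call $f_i$ the \emph{colour} of $L_i$. A product of colours corresponds to parallel copies of the component.

At $\alpha=v^N$ with $N\geq1$, we obtain, up to the normalising factor, the Reshetikhin--Turaev invariant for $U_v(\mathfrak{gl}_N)$. Here $L_i$ is coloured by the virtual module with character $f_i(x_1,\dots,x_N)$; see \cite{Tu,AiMo,LiZh}. For the unknot with zero framing, the colour $p_k$ gives
\[
\gamma_k:=\frac{1-a^k}{1-q^k}\,.
\]

\begin{defn}{\rm
A \emph{balanced pair} $(L,W)$ consists of two disjoint framed links in $S^3$, possibly empty, such that:
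\begin{enumerate}[(i)]
\item all framings and pairwise linking numbers of $L$ are zero;
\item the total linking number of each component of $L$ with $W$ is zero;
\item the sum of all the entries of the linking matrix of $W$ is zero.
\end{enumerate}
The components of $W$ are always coloured by $p_1$, and we write $\langle L,W;f_1,\dots,f_m\rangle$ for the invariant of $L\cup W$.}
\end{defn}

\subsection{Links in the solid torus}\label{subsec-torus}
Fix $N\geq1$, and let $\rho:=\frac12(N-1,N-3,\dots,1-N)$. For a dominant weight $\mu\in\Z^N$, the Schur polynomial $s_\mu$ is a Laurent polynomial in $x=(x_1,\dots,x_N)$, and $d_\mu:=s_\mu(q^\rho)$ is the quantum dimension. Let $\cP_N$ be the set of dominant weights whose entries add up to zero. For $\lambda\in\cP_N$, we set $l_i:=\lambda_i+N-i$, and we write
\[
f[\lambda]:=f|_N(q^{l_1},\dots,q^{l_N})
\]
for a colour $f$. The quantum dimension and the twist are the following elements of $\Zq$:
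\begin{equation}\label{dim}
d_\lambda=\prod_{i<j}\frac{q^{l_i}-q^{l_j}}{q^{N-i}-q^{N-j}}\,,\qquad \theta_\lambda:=q^{(\lambda,\lambda+2\rho)/2}.
\end{equation}

Let $(U\cup L,W)$ be a balanced pair in which $U$ is an unknotted component. Then $L\cup W$ lies in the solid torus $S^3\setminus U$, whose core we orient so that it links $U$ positively. Each $L_i$ has winding number zero, and $W$ has total winding number zero.

Colour $L$ by $f_1,\dots,f_m$ as above, and cut the cabled link along a disc bounded by $U$. The resulting tangle defines an endomorphism $T$ of a tensor product of equally many copies of the vector representation $V$ and of $V^*$. We include the normalising factor in $T$, and we set
\begin{equation}\label{def-F}
F(x):=\Tr(xT)=\sum_{\lambda\in\cP_N}c_\lambda\,s_\lambda(x).
\end{equation}
Here $x$ acts as an element of the diagonal torus, and $c_\lambda$ is the trace of $T$ on the multiplicity space of the simple module of highest weight $\lambda$. The sum is finite, and it is multilinear in the colours.

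On this simple module, a meridian coloured by $f$ acts by the scalar $f[\lambda]$, and the full twist acts by $\theta_\lambda$; see \cite[Section 3.3]{BaKi}. Therefore, we have
\begin{eqnarray}
\langle U\cup L,W;f,f_1,\dots,f_m\rangle|_N&=&\sum_\lambda c_\lambda\,d_\lambda\,f[\lambda]\,,\label{meridian}\\
\langle L^{\varepsilon},W^{\varepsilon};f_1,\dots,f_m\rangle|_N&=&\sum_\lambda c_\lambda\,d_\lambda\,\theta_\lambda^{\varepsilon}\,,\label{twist}
\end{eqnarray}
where $(L^\varepsilon,W^\varepsilon)$ is obtained from $(L,W)$ by a full twist of sign $\varepsilon=\pm1$ along the disc. This pair is again balanced.

\begin{lem}\label{lem-det}
Multiplying one of the colours $f_i$ by $e_N$ multiplies $F(x)$ by $q^{N(N-1)/2}$.
\end{lem}

\begin{proof}
We add a parallel copy of $L_i$ coloured by the one-dimensional module of character $e_N$. The pivotal element acts trivially on this module, and its braiding with a module of degree $n$ is $v^n$ times the flip. The new component has zero framing, zero winding number, and zero linking number with $W$ and with each $L_j$. So only its normalising factor $v^{(N-1)N}$ remains.
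\end{proof}

\section{Schur elements and the full twist}\label{sec-omega}

\subsection{The series $\Omega$}
We define
\begin{equation}\label{def-omega}
u_k:=\frac{p_k-\gamma_k}{1-q^k}\quad(k\geq1)\qquad\text{and}\qquad \Omega(t):=\exp\Bigl(\sum_{k\geq1}u_k\frac{t^k}{k}\Bigr).
\end{equation}
In $N$ variables, with the usual notation for $q$-Pochhammer symbols, this reads
\begin{equation}\label{euler}
\Omega(t)|_N=\prod_{i=1}^N\frac{(tq^{N-i};q)_\infty}{(tx_i;q)_\infty}\,.
\end{equation}
By Euler's expansions of $(y;q)_\infty^{\pm1}$, each coefficient of $\Omega(t)^{\pm1}|_N$ has its own coefficients in $\Zq$ after multiplication by a product of polynomials $(q)_k$.

\begin{rem}{\rm
The Markov trace with $z=0$ on ${\rm H}_n$ is $\sum_\lambda\chi^\lambda/S_\lambda$, where the Schur elements satisfy $1/S_\lambda=(1-q)^ns_\lambda(1,q,q^2,\dots)$. By the Cauchy formula, $\Omega(t)$ is the series
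\[
\sum_{n\geq0}\Bigl(\frac{t}{1-q}\Bigr)^n\sum_{\lambda\vdash n}\frac{s_\lambda}{S_\lambda}
\]
divided by its value on the unknot. \hfill$\triangle$}
\end{rem}

\subsection{Values at infinity}
Let $S$ be a commutative ring, and let $D\in S[t]$ be a polynomial of degree $d$ whose constant and leading coefficients are units.

\begin{defn}{\rm
A series $f\in S[[t]]$ \emph{has denominator} $D$ if $Df$ is a polynomial of degree at most $d$. In this case, $f(\infty)\in S$ is the coefficient of $t^d$ in $Df$, divided by the leading coefficient of $D$.}
\end{defn}

The value $f(\infty)$ does not depend on $D$, as one sees by comparing two denominators with their product. It does not change if $t$ is multiplied by a unit.

A series $f$ in $t_1,\dots,t_m$ has denominator $D$ if $D(t_i)f$ has degree at most $d$ in $t_i$, for every $i$. We may then evaluate the variables at infinity one after the other. The result does not depend on the order, and we denote it again by $f(\infty)$.

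For $k\geq1$, we set
\[
D_k(t):=(t^{k!}-1)^k.
\]
The point of the next result is that $D_k$ depends neither on $N$ nor on $\lambda$.

\begin{prop}\label{prop-twist}
Let $N,k\geq1$, $\lambda\in\cP_N$ and $\varepsilon=\pm1$. The series $\Omega(t)^\varepsilon[\lambda]$ has coefficients in $\Zq$. Modulo $(q)_k$, the series $d_\lambda\,\Omega(t)^\varepsilon[\lambda]$ has denominator $D_k$, and its value at infinity is $d_\lambda\theta_\lambda^\varepsilon$.
\end{prop}

\begin{proof}
Define integers $m_j$, almost all zero, by
\begin{equation}\label{def-m}
\sum_{i=1}^N(q^{N-i}-q^{l_i})=(1-q)\sum_{j\in\Z}m_jq^j.
\end{equation}
Then $u_n[\lambda]=-\sum_jm_jq^{jn}$, so
\begin{equation}\label{product}
\Omega(t)[\lambda]=\prod_j(1-tq^j)^{m_j}.
\end{equation}
This proves the first assertion. Differentiating (\ref{def-m}) once and twice at $q=1$, we obtain
\[
\sum_jm_j=\sum_i\lambda_i=0,\qquad \sum_jjm_j=\sum_i\left(\binom{l_i}{2}-\binom{N-i}{2}\right)=\frac{(\lambda,\lambda+2\rho)}{2}\,.
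\]
So (\ref{product}) is a quotient of two polynomials of the same degree, and its value at infinity is $\theta_\lambda$.

It remains to show that $D_k$ is a denominator. Let $\zeta$ be a root of unity of order $r\leq k$, let $s:=\lfloor k/r\rfloor$, and put $q=\zeta e^h$. It is enough to work modulo $h^s$. We may assume that $d_\lambda\not\equiv0$ modulo $h^s$, since otherwise the series is zero.

For $b\in\Z/r\Z$, let $n_b$ be the number of $i$ with $N-i\equiv b$, and let $n_b+\eta_b$ be the number of $i$ with $l_i\equiv b$. We have $\sum_b\eta_b=0$ and $n_b-\lfloor N/r\rfloor\in\{0,1\}$. By (\ref{dim}), the order of vanishing of $d_\lambda$ at $\zeta$ is
\[
\sum_b\left(\binom{n_b+\eta_b}{2}-\binom{n_b}{2}\right)=\sum_b\left(\binom{\eta_b}{2}+\bigl(n_b-\lfloor N/r\rfloor\bigr)\eta_b\right).
\]
Each term on the right is $\eta_b(\eta_b\pm1)/2$, which is non-negative and at least $|\eta_b|-1$. As the sum is at most $s-1$, we deduce that
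\begin{equation}\label{eta-bound}
|\eta_b|\leq s\qquad\text{for all }b.
\end{equation}
Let $M_b:=\sum_{j\equiv b}m_j$. By (\ref{def-m}), we have
\begin{equation}\label{M-eta}
M_{b-1}-M_b=\eta_b\qquad\text{and}\qquad\sum_bM_b=0.
\end{equation}
Hence $|M_b|\leq(r-1)s$.

Now set $w_b:=t\zeta^b/(1-t\zeta^b)$, so that $1-tq^j=(1-t\zeta^j)\bigl(1-(e^{jh}-1)w_j\bigr)$. The coefficient of $h^n$ in $\Omega(t)^\varepsilon[\lambda]$ is the product of $\prod_b(1-t\zeta^b)^{\varepsilon M_b}$ with a polynomial of degree at most $n$ in the $w_b$. This rational function has no pole at infinity. For $n<s$, its poles lie at $r$-th roots of unity and have order at most $(r-1)s+s-1<k$. So its product with $D_k$ is a polynomial of degree at most $\deg D_k$.
\end{proof}

\begin{exmp}{\rm
Let $N=2$. By Lemma \ref{lem-det}, we may set $x_1x_2=q$. The $q$-Gauss sum then gives
\[
\Omega(t)^{-1}|_2=\sum_{n\geq0}\frac{(x_1;q)_n(x_2;q)_n}{(q)_n}\,\frac{t^n}{(tq;q)_n}\,.
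\]
At $t=\infty$, the last factor becomes $(-1)^nq^{-n(n+1)/2}$, and we recover the inverse of Habiro's twist element \cite{Ha2}. \hfill$\triangle$}
\end{exmp}

\section{Integrality for links in the solid torus}\label{sec-int}

We keep the setting of Subsection \ref{subsec-torus}. Thus $N\geq1$ is fixed, $a=q^N$, and $(U\cup L,W)$ is a balanced pair with $U$ unknotted. The whole section is devoted to the following result.

\begin{thm}\label{thm-int}
Assume that the colours $f_1,\dots,f_m$ belong to the $\Zq$-algebra generated by $\Lambda$ and $u_1,u_2,\dots$. Then the coefficients $c_\lambda$ in $(\ref{def-F})$ belong to $\Zq$.
\end{thm}

\subsection{A state sum}
Let $\mathsf{e}_1,\dots,\mathsf{e}_N$ be the standard basis of $V$, and define
\[
R(\mathsf{e}_i\otimes\mathsf{e}_j):=\left\{\begin{array}{ll}q\,\mathsf{e}_j\otimes\mathsf{e}_i&\text{if }i\leq j,\\[0.2em]
\mathsf{e}_j\otimes\mathsf{e}_i+(q-1)\,\mathsf{e}_i\otimes\mathsf{e}_j&\text{if }i>j.\end{array}\right.
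\]
Let $A$ be the $\Zq$-algebra generated by the entries of a matrix $X=(X_{ij})$, subject to the condition that $X\otimes X$ commutes with $R$. With the coproduct $\Delta(X_{ij})=\sum_kX_{ik}\otimes X_{kj}$, this is the quantum matrix bialgebra of Dipper and Donkin. We will use the following facts from \cite{DiDo,Do}.
\begin{enumerate}[({A}1)]
\item The quantum exterior powers of $V$ are $A$-comodules, free over $\Zq$, with formal characters $e_k$.
\item Over any field, the class of a finite-dimensional comodule in the Grothendieck group is determined by its formal character.
\item Let $\zeta\in\C$ have finite order $r$, and let $A_\zeta$ be the specialisation of $A$ at $q=\zeta$. Let $\C[Y]$ be the bialgebra of polynomial functions of an $N\times N$ matrix $Y$. There is a bialgebra homomorphism $\Fr:\C[Y]\to A_\zeta$ with $\Fr(Y_{ij})=X_{ij}^r$.
\end{enumerate}

The \emph{trace} of a comodule is the sum of its diagonal matrix coefficients. By (A1) and (A2), there is a ring homomorphism $f\mapsto\chi_f$ from $\Lambda$ to $A$ such that, over any field, $\chi_f$ is the trace of every virtual comodule with formal character $f(x_1,\dots,x_N)$. Applying this to comodules pulled back by $\Fr$, we obtain
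\begin{equation}\label{frob}
\chi_{p_{rs}}=\Fr(\Tr\, Y^s)\qquad\text{and}\qquad\chi_{e_N^r}=\Fr(\det Y)\qquad\text{in }A_\zeta\,.
\end{equation}

A diagonal matrix $g$ defines a character $X_{ij}\mapsto\delta_{ij}g_i$ of $A$, which we also denote by $g$. The identity matrix gives the counit $\mathbf{1}$, and we set $\kappa:={\rm diag}(q^{N-1},\dots,q,1)$.

We also have the two standard bilinear forms $\br^{\pm}$ on $A$ that record the matrix entries of the cabled positive and negative crossings \cite[Chapter VIII]{Ka}. On generators, they are given by
\[
R^{\pm1}(\mathsf{e}_j\otimes\mathsf{e}_l)=\sum_{i,k}\br^\pm(X_{ij},X_{kl})\,\mathsf{e}_k\otimes\mathsf{e}_i\,.
\]
They are \emph{multiplicative}: we have $\br^\pm(1,z)=\mathbf{1}(z)$ and $\br^\pm(yy',z)=\sum\br^\pm(y,z_{(1)})\,\br^\pm(y',z_{(2)})$, and similarly in the second argument. These rules hold up to the order of the Sweedler factors, which will play no role.

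\begin{lem}\label{lem-state}
There is a diagram of $L\cup W$ in the annulus for which $F(x)$ is computed as follows. Put $\chi_{f_i}$ on $L_i$ and $\chi_{p_1}$ on each component of $W$. Distribute each of these elements along its component by an iterated coproduct. Apply $\br^\pm$ at each crossing, $\kappa^{\pm1}$ or $\mathbf{1}$ at each extremum, and $x^{\pm1}$ at each passage through the cut, according to its direction. Then multiply the results.
\end{lem}

\begin{proof}
Draw the cut link in a rectangle, with the blackboard framing and with both strands pointing upwards at each crossing. If all colours are $p_1$, then $F(x)$ is the normalising factor times the usual sum over the labellings of the arcs by $1,\dots,N$ \cite{Tu}. In this sum, a crossing contributes an entry of the standard braiding of $V$ or of its inverse. An extremum contributes an entry of $K^{\pm1}$ or of the identity, where $K=v^{1-N}\kappa$. A passage through the cut contributes an entry of $x^{\pm1}$.

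The standard braiding differs from $v^{-1}R$ only in the entries where two distinct labels cross each other. If $i$ enters on the left and $j$ on the right, then passing to $v^{-1}R$ multiplies the entry by $v^{{\rm sgn}(j-i)}$, for either sign of crossing. In a given labelling, the arcs labelled $i$ form a cycle $C_i$ in the annulus. The total factor is $v$ raised to the sum of the intersection numbers $C_i\cdot C_j$ for $i<j$, and these numbers are zero. So we may use $v^{-1}R$ as the braiding.

For general colours $f_i=\ch(b_i)$, we apply this to the cabled diagram. Since the pair is balanced, the factors $v^{\mp1}$ at the crossings outside the $b_i$ cancel. So we may use $R^{\pm1}$ at these crossings.

The exponents of $K$ along a component add up to its rotation number. By Whitney's parity formula, this number is odd for each $L_i$, and the total for $W$ has the parity of $|W|$. By adding pairs of curls of opposite signs, we arrange that it is $1$ for each $L_i$ and $|W|$ for $W$. Replacing $K$ by $\kappa$ then absorbs the normalising factor.

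Finally, the sum over the labels along the cable of $L_i$ is the iterated coproduct of $\Tr(b_iX^{\otimes n_i})$. By Schur--Weyl duality and (A2), this element is $\chi_{f_i}$.
\end{proof}

The Schur polynomials form a $\Z$-basis of the symmetric Laurent polynomials. So Lemma \ref{lem-state} already proves Theorem \ref{thm-int} for colours in $\Lambda$.

The recipe of the lemma makes sense for arbitrary elements $y_1,\dots,y_m$ of $A$ in place of the $\chi_{f_i}$, once we fix a starting point on each component. We denote its result by $\Phi_x(y_1,\dots,y_m)$.

\subsection{The state sum near a root of unity}
Let $\zeta$ be a root of unity of order $r$. We set $\cO:=\C[[h]]$ and $q=\zeta e^h$, and we write $A_\cO:=\cO\otimes A$. Let $\mathfrak{m}\subset\C[Y]$ be the ideal of functions that vanish at the identity matrix. Let $I\subset A_\cO$ be the inverse image of $\Fr(\mathfrak{m})$ under reduction modulo $h$. It is an $\cO$-submodule, and it contains $hA_\cO$.

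\begin{lem}\label{lem-I}
Let $y\in I$.
\begin{enumerate}[(a)]
\item Every iterated coproduct of $y$ is a sum of pure tensors, each of which has a factor in $I$.
\item The values $\mathbf{1}(y)$, $\kappa^{\pm1}(y)$, $\br^\pm(y,z)$ and $\br^\pm(z,y)$ are divisible by $h$, for all $z\in A_\cO$.
\item For $x\in(\C^\times)^N$, the bialgebra automorphism ${\rm Ad}_x:X_{ij}\mapsto x_ix_j^{-1}X_{ij}$ preserves $I$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from $\Delta(\mathfrak{m})\subset\mathfrak{m}\otimes\C[Y]+\C[Y]\otimes\mathfrak{m}$ and $hA_\cO\subset I$. For (c), note that ${\rm Ad}_x$ corresponds under $\Fr$ to the conjugation of $Y$ by $x^r$, which preserves $\mathfrak{m}$.

For (b), we work in $A_\zeta$. As $\kappa^r$ is the identity matrix, each of $\mathbf{1}$ and $\kappa^{\pm1}$ sends $\Fr(g)$ to $g(1)$. Next, the map $y\mapsto\bigl(\br^\pm(y,X_{kl})\bigr)_{k,l}$ is a homomorphism or an anti-homomorphism to the algebra of matrices. It sends $X_{ii}$ to a diagonal matrix whose entries are powers of $\zeta$. For $i\neq j$, it sends $X_{ij}$ either to $0$ or to $\zeta^{\pm1}-1$ times an off-diagonal matrix unit. So it sends $X_{ij}^r$ to $\delta_{ij}$ times the identity, also when $r=1$.

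By (A3) and multiplicativity, we deduce that $\br^\pm(\Fr(g),z)=g(1)\,\mathbf{1}(z)$ for all $g$ and $z$. The same argument applies to $\br^\pm(z,\Fr(g))$.
\end{proof}

\begin{lem}\label{lem-count}
Let $x\in(\C^\times)^N$. Assume that $y_1,\dots,y_m$ are written as products of elements of $A_\cO$, and that at least $2n$ of all these factors lie in $I$. Then $\Phi_x(y_1,\dots,y_m)\in h^n\cO$.
\end{lem}

\begin{proof}
The exponents of $x$ along $L_i$ add up to zero. For a linear form $\varphi$ on $A_\cO$, the convolution $x*\varphi*x^{-1}$ is $\varphi\circ{\rm Ad}_x$. So we may remove the characters $x^{\pm1}$ from $L_i$, provided that we apply a suitable power of ${\rm Ad}_x$ to each remaining tensor factor.

We now expand all products, using the multiplicativity of $\Delta$, of the characters and of $\br^\pm$. Each factor of each $y_i$ is then subjected to its own iterated coproduct. The result is a sum of products of local terms with values in $\cO$. A local term is either a character applied to one tensor factor, or a form $\br^\pm$ applied to two. Each tensor factor occurs in exactly one local term, and the characters $x^{\pm1}$ are applied only to factors coming from $W$.

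By Lemma \ref{lem-I}(a) and (c), we can write the sum so that each summand has at least $2n$ tensor factors in $I$ coming from $L$. These occupy at least $n$ local terms. Each of these local terms is divisible by $h$, by Lemma \ref{lem-I}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-int}]
Take for each $f_i$ the product of an element of $\Lambda$ with some factors $p_k-\gamma_k$. We know that $F(x)$ has coefficients in $\Zq$. By multilinearity, it is enough to show that they are divisible by the product of all the corresponding polynomials $1-q^k$. This can be checked at each root of unity $\zeta$. If $r$ is the order of $\zeta$, and $n$ is the total number of factors with $r\mid k$, we have to show that $F(x)$ is divisible by $h^n$.

By Lemma \ref{lem-det}, we do not change $F(x)$ if we replace each factor with $k=rs$ by
\[
g_k:=p_k-\gamma_k-s\,\bigl(e_N^r-q^{rN(N-1)/2}\bigr).
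\]
We have $\gamma_k\equiv N$ modulo $h$. So, by (\ref{frob}), the reduction of $\chi_{g_k}$ is the image under $\Fr$ of
\[
\Tr\,Y^s-N-s\,(\det Y-1).
\]
This function and its differential vanish at the identity matrix, so it lies in $\mathfrak{m}^2$. Thus $\chi_{g_k}$ is the sum of an element of $hA_\cO$ and of products of two elements of $I$.

After expansion, $F(x)$ is a sum of terms $h^{n-j}\,\Phi_x(y_1,\dots,y_m)$ in which $2j$ factors lie in $I$. By Lemma \ref{lem-count}, we have $F(x)\in h^n\cO$ for every $x\in(\C^\times)^N$. Hence all the coefficients of the Laurent polynomial $F$ are divisible by $h^n$.
\end{proof}

\section{Invariants for homology spheres and links in them}\label{sec-inv}

\subsection{The surgery formula}
Let $W$ be a link in a homology sphere $M$. A \emph{presentation} of $(M,W)$ is a balanced pair $(L,W)$ together with signs $\varepsilon_1,\dots,\varepsilon_m$, such that surgery along $L$ with framings $\varepsilon_i$ yields $M$ with the given link.

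Presentations exist. Indeed, it is standard that $M$ is obtained by $\pm1$ surgeries on a link $L$ with vanishing linking numbers. We move $W$ into the complement of $L$. Sliding a strand of $W$ over $L_i$ changes the linking number with $L_i$ by $\pm1$ and does not change the others, so we can achieve Condition (ii). We then choose the framing of $W$ to satisfy Condition (iii).

To a presentation, we attach the series
\begin{equation}\label{def-Z}
Z_{L,W}(t_1,\dots,t_m):=\bigl\langle L,W;\,\Omega(t_1)^{-\varepsilon_1},\dots,\Omega(t_m)^{-\varepsilon_m}\bigr\rangle .
\end{equation}
Note that the colours are applied with the zero framing of $L$.

If $L_i$ is unknotted, we may \emph{blow it down}: we delete it and perform a full twist of sign $-\varepsilon_i$ along a disc that it bounds. This gives another presentation of $(M,W)$.

\begin{prop}\label{prop-Z}
The series $Z_{L,W}$ has coefficients in $\cR$. For every $k\geq1$, it has denominator $D_k$ modulo $(q)_k$, so it has a value $Z_{L,W}(\infty)\in\hR$. This value does not change when a component is blown down.
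\end{prop}

\begin{proof}
Fix $N\geq1$. We apply Theorem \ref{thm-int} with a distant unknot $U$, so that $F(x)$ is a constant equal to the invariant of $(L,W)$. The coefficients of $\Omega(t)^{\pm1}$ lie in $\Q[u_1,u_2,\dots]$, so those of $Z_{L,W}|_N$ lie in $\Q[q^{\pm1}]$. By (\ref{euler}), each of them lies in $\Zq$ after multiplication by a polynomial with integer coefficients and leading coefficient $\pm1$. So it lies in $\Zq$. The first assertion follows from Lemma \ref{lem-ring}(a).

Assume that $L_i$ is unknotted, and take it as the component $U$. Fix a monomial in the variables other than $t_i$. By (\ref{meridian}), its coefficient in $Z_{L,W}|_N$ is a finite sum
\[
\sum_{\lambda\in\cP_N}c_\lambda\,d_\lambda\,\Omega(t_i)^{-\varepsilon_i}[\lambda],
\]
and $c_\lambda\in\Zq$ by the argument just given. By Proposition \ref{prop-twist}, this series has denominator $D_k$ modulo $(q)_k$, and its value at infinity is $\sum_\lambda c_\lambda d_\lambda\theta_\lambda^{-\varepsilon_i}$. This holds for all $N\geq1$ with the same $D_k$.

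By Lemma \ref{lem-ring}(a) and (\ref{twist}), we obtain two statements over $\cR/(q)_k\cR$. First, $Z_{L,W}$ has denominator $D_k$ in the variable $t_i$. Second, its value at $t_i=\infty$ is the series of the presentation obtained by blowing down $L_i$.

Now let the presentation be arbitrary. Each component of $L$ can be unknotted by changing some of its self-crossings. A crossing change is a full twist along a small disc that the two strands cross in opposite directions. Hence $(L,W)$ is obtained, by successively blowing down the boundaries of disjoint such discs, from a presentation $(L^*,W)$ in which all the components of $L^*$ are unknotted.

The series $Z_{L^*,W}$ has denominator $D_k$ modulo $(q)_k$. We obtain $Z_{L,W}$ from it by evaluating some variables at infinity, so $Z_{L,W}$ has the same denominator. The values at infinity for different $k$ are compatible, because they do not depend on the choice of denominator. The last assertion follows by evaluating $t_i$ first.
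\end{proof}

Let $\omega_k^{\pm}$ be the coefficient of $t^{k\cdot k!}$ in $D_k(t)\,\Omega(t)^{\pm1}$. It lies in $\Q[u_1,u_2,\dots]$, and we have the finite formula
\begin{equation}\label{finite}
Z_{L,W}(\infty)\equiv\langle L,W;\omega_k^{-\varepsilon_1},\dots,\omega_k^{-\varepsilon_m}\rangle\quad\bmod\ (q)_k\cR\,.
\end{equation}

\subsection{Values at roots of unity}

\begin{lem}\label{lem-subst}
Let $N\geq1$ and let $\zeta$ be a root of unity. Let $\Theta^{+},\Theta^-\in\C\otimes\Lambda$ satisfy
\begin{equation}\label{kirby}
d_\lambda\,\Theta^{\pm}[\lambda]=d_\lambda\,\theta_\lambda^{\pm1}\qquad\text{at $q=\zeta$, for all }\lambda\in\cP_N .
\end{equation}
If all the components of $L$ are unknotted, then $Z_{L,W}(\infty)|_N$ and $\langle L,W;\Theta^{-\varepsilon_1},\dots,\Theta^{-\varepsilon_m}\rangle|_N$ have the same value at $q=\zeta$.
\end{lem}

\begin{proof}
We use (\ref{finite}), with $k$ equal to the order of $\zeta$, and we replace $\omega_k^\pm$ by $\Theta^\pm$ on one component at a time. By (\ref{meridian}), each step changes the invariant by $\sum_\lambda c_\lambda d_\lambda\,(\Theta^\pm-\omega_k^\pm)[\lambda]$. By Theorem \ref{thm-int}, the $c_\lambda$ lie in $\C[q^{\pm1}]$. Each term vanishes at $\zeta$, by (\ref{kirby}) and Proposition \ref{prop-twist}.
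\end{proof}

We now recall the definition of $\tau_{N,r}$ for $r>N\geq1$; see \cite{ReTu,TuWe,BaKi}. Until the end of this subsection, $q^y$ means $e^{2\pi iy/r}$, and $v=q^{1/2}$.

Let $\Pi$ and $Q$ be the weight lattice and the root lattice of $\mathfrak{sl}_N$. Let $\mu$ run over the partitions with fewer than $N$ rows and at most $r-N$ columns. Let $\nu\in\Pi$ be the orthogonal projection of $\mu+\rho$, and set $\vartheta_\mu:=q^{(|\nu|^2-|\rho|^2)/2}$. For $\varepsilon=\pm1$, the sum $G_\varepsilon:=\sum_\mu d_\mu^2\vartheta_\mu^\varepsilon$ is non-zero. We define
\begin{equation}\label{def-Theta}
\Theta^{-\varepsilon}:=\frac1{G_\varepsilon}\sum_\mu d_\mu\,\vartheta_\mu^{\varepsilon}\,v^{(1-N)|\mu|}\,s_\mu\ \in\C\otimes\Lambda .
\end{equation}
The $\mathfrak{sl}_N$ and $\mathfrak{gl}_N$ invariants of a balanced pair agree, since their ratio depends only on the linking matrix. So the Reshetikhin--Turaev formula reads
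\begin{equation}\label{def-tau}
\tau_{N,r}(M,W)=v^{(1-N)|W|}\,\langle L,W;\Theta^{-\varepsilon_1},\dots,\Theta^{-\varepsilon_m}\rangle|_N\,.
\end{equation}
Here $W$ carries the vector representation and a framing whose total self-linking number in $M$ is zero. The number $\tau_{N,r}(M,W)$ is a topological invariant of $(M,W)$. It is normalised by $\tau_{N,r}(S^3,\varnothing)=1$, and it equals $1$ when $N=1$.

\begin{lem}\label{lem-gauss}
The colours $(\ref{def-Theta})$ satisfy $(\ref{kirby})$ for $\zeta=e^{2\pi i/r}$.
\end{lem}

\begin{proof}
This is a classical Gauss sum. Set $\Sigma(\nu,\nu'):=\sum_{w\in\mathfrak{S}_N}{\rm sgn}(w)\,q^{(w\nu,\nu')}$. By the Weyl character formula, $d_\lambda\Theta^{-\varepsilon}[\lambda]$ equals
\[
\sum_\nu q^{\varepsilon|\nu|^2/2}\,\Sigma(\nu,\rho)\,\Sigma(\nu,\lambda+\rho)
\]
up to a factor independent of $\lambda$. The sum runs over the weights in the open fundamental alcove of $\mathfrak{S}_N\ltimes rQ$. The summand is invariant under this group and vanishes on the walls, so we may sum over $\Pi/rQ$ instead.

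For $\beta\in\Pi$, completing the square shows that $\sum_{\nu\in\Pi/rQ}q^{\varepsilon|\nu|^2/2+(\nu,\beta)}$ is a constant multiple of $q^{-\varepsilon|\beta|^2/2}$. We apply this with $\beta=w\rho+w'(\lambda+\rho)$. We find that $d_\lambda\Theta^{-\varepsilon}[\lambda]$ is a constant multiple of $q^{-\varepsilon|\lambda+\rho|^2/2}\,\Sigma(\rho,\lambda+\rho)$, and hence of $d_\lambda\theta_\lambda^{-\varepsilon}$. The case $\lambda=0$ shows that the last constant is $1$.
\end{proof}

\subsection{The invariant}
We can now prove our main result.

\begin{thm}\label{thm-main}
Let $M$ be a homology sphere and let $W$ be a link in $M$, possibly empty. There exists a unique element $J(M,W)\in\hR$ such that, for all $r>N\geq1$,
\begin{equation}\label{main}
J(M,W)|_N=v^{(N-1)|W|}\,\tau_{N,r}(M,W)\qquad\text{at }v=e^{\pi i/r}.
\end{equation}
It has the following properties.
\begin{enumerate}[(a)]
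\item For every presentation, we have $J(M,W)=Z_{L,W}(\infty)$.
\item The element $P(M,W):=(v/\alpha)^{|W|}J(M,W)$ of $\hR[\alpha,v]$ satisfies
\[
\alpha\,P(M,W_+)-\alpha^{-1}P(M,W_-)=(v-v^{-1})\,P(M,W_0).
\]
Moreover, $P(S^3,W)$ is the HOMFLYPT polynomial of $W$, with value $\delta$ on the unknot.
\item The invariant $J_M:=J(M,\varnothing)$ satisfies $J_{M\#M'}=J_MJ_{M'}$ and $J_{-M}(a,q)=J_M(a^{-1},q^{-1})$.
\item For $N\geq2$, the element $J_M|_N$ of $\Hab$ is the unified $\mathfrak{sl}_N$ invariant of Habiro and L\^e.
\end{enumerate}
\end{thm}

\begin{proof}
Uniqueness follows from Lemma \ref{lem-ring}(c). Take any presentation. As in the proof of Proposition \ref{prop-Z}, we may assume that all the components of $L$ are unknotted, without changing $Z_{L,W}(\infty)$. Then $Z_{L,W}(\infty)$ satisfies (\ref{main}), by Lemmas \ref{lem-subst} and \ref{lem-gauss} together with (\ref{def-tau}). This proves the existence and (a).

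The three links of a skein triple have the same total linking number with each $L_i$. So they admit presentations with the same $L$. Correcting their framings to satisfy Condition (iii) turns (\ref{skein}) into the relation in (b). This relation therefore holds for each coefficient of the series (\ref{def-Z}), and so for its value at infinity. For $M=S^3$, we take $L$ empty.

The invariants $\tau_{N,r}$ are multiplicative under connected sum, and they are conjugated when the orientation is reversed. So (c) follows from uniqueness. Finally, the invariant of \cite{HaLe} is an element of $\Hab$ whose value at $e^{2\pi i/r}$ is $\tau_{N,r}(M)$ for all large $r$. So (d) follows from Lemma \ref{lem-ring}(b).
\end{proof}

\section{Dependence on the rank}\label{sec-rank}

In this section, $W$ is empty. We write $J_M^N:=J_M|_N$, which now makes sense for every $N\in\Z$.

\subsection{Polynomiality and symmetry}

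\begin{prop}\label{prop-poly}
Let $\zeta$ be a root of unity of order $r$, and let $n\in\Z$. There exist polynomials $\varphi_0,\varphi_1,\dots$ over $\Q(\zeta)$ such that
\[
J_M^N(\zeta e^h)=\sum_{j\geq0}\varphi_j(N)\,h^j\qquad\text{for all integers }N\equiv n\bmod r.
\]
\end{prop}

\begin{proof}
Modulo a given power of $h$, we may replace $J_M$ by an element $f$ of $\cR$. For $N\equiv n$, we have $f|_N=f(\zeta^ne^{Nh},\zeta e^h)$. This is a Laurent series in $h$ whose coefficients are polynomials in $N$. It has no pole, because $f|_N\in\Zq$.
\end{proof}

\begin{prop}\label{prop-sym}
We have $J_M(a,q^{-1})=J_M(a,q)$, and hence $J_M^{-N}(q)=J_M^N(q^{-1})$. Moreover, $J^0_M=J_M^{\pm1}=1$.
\end{prop}

\begin{proof}
The substitution $v\mapsto-v^{-1}$ fixes the invariant $[\,\cdot\,]$ of every link. It multiplies $\alpha/v$ by $-q$, and it exchanges the characters of ${\rm H}_n$ that are labelled by conjugate partitions. Its effect on $\langle\,\cdot\,\rangle$ is therefore to replace the colour $p_k$ by $(-q)^k(-1)^{k-1}p_k=-q^kp_k$.

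It also replaces $\gamma_k$ by $-q^k\gamma_k$, and so $u_k$ by $q^{2k}u_k$. Thus, it changes the series (\ref{def-Z}) only by multiplying each $t_i$ by $q^2$. This does not affect the value at infinity.

At $\alpha=1$, the $\gamma_k$ vanish, and so does the invariant of every non-empty link. Hence $J_M^0=1$. Finally, $J_M^1=1$ by (\ref{main}) and Lemma \ref{lem-ring}(b).
\end{proof}

\subsection{Periodicity}

\begin{thm}\label{thm-period}
Let $\zeta$ be a root of unity of order $r$. Then $J_M^N(\zeta)$ depends only on the class of $N\in\Z$ modulo $r$.
\end{thm}

\begin{proof}
By Proposition \ref{prop-poly}, it is enough to consider the integers $N\geq1$ in a fixed class $n$. Choose a presentation of $M$ whose components are unknotted. If $r=1$, then Lemma \ref{lem-subst} with $\Theta^\pm=1$ gives $J_M^N(1)=1$. So let $r\geq2$.

Let $\lambda\in\cP_N$ be such that $d_\lambda(\zeta)\neq0$. We use the notation of the proof of Proposition \ref{prop-twist}, with $k=r$. By (\ref{eta-bound}), the vector $\eta=(\eta_b)$ belongs to the finite set $\{-1,0,1\}^r$. At $q=\zeta$, we have
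\[
p_j[\lambda]=\frac{1-\zeta^{jn}}{1-\zeta^j}+\sum_b\eta_b\,\zeta^{jb}\quad(1\leq j<r)\qquad\text{and}\qquad\theta_\lambda=\zeta^{\sum_bbM_b}.
\]
Since $\sum_b\eta_b=0$, the values $p_1[\lambda],\dots,p_{r-1}[\lambda]$ determine $\eta$. By (\ref{M-eta}), they then determine $\theta_\lambda$. Interpolating on a finite set, we find $\Theta^\pm\in\C[p_1,\dots,p_{r-1}]$ that satisfy (\ref{kirby}) simultaneously for all $N\geq1$ in the class $n$.

By Lemma \ref{lem-subst}, $J_M^N(\zeta)$ is the value at $\zeta$ of $f|_N$, where $f:=\langle L;\Theta^{-\varepsilon_1},\dots,\Theta^{-\varepsilon_m}\rangle\in\C\otimes\cR$. For $j<r$, the Schur elements of ${\rm H}_j$ do not vanish at $\zeta$. So $p_j=\ch(b)$ for a linear combination $b$ of braids whose coefficients are regular at $\zeta$. The invariant $[\,\cdot\,]$ of a link lies in $\Z[\alpha^{\pm1},v^{\pm1},(1-q)^{-1}]$. Hence $f$ is a Laurent polynomial in $a$ whose coefficients are regular at $\zeta$. We conclude that $J_M^N(\zeta)=f(\zeta^n,\zeta)$.
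\end{proof}

The following statements are immediate from Theorem \ref{thm-period}, Proposition \ref{prop-sym} and (\ref{main}).

\begin{cor}
Let $M$ be a homology sphere.
\begin{enumerate}[(a)]
\item For $N>N'$, the invariants $J_M^N$ and $J_M^{N'}$ have the same image in $\Z[q]/(q^{N-N'}-1)$.
\item Let $n$ be the remainder of $N$ modulo $r$. Then $J_M^N(e^{2\pi i/r})$ equals $\tau_{n,r}(M)$ if $n\neq0$. It equals $1$ if $N\equiv0,\pm1$ modulo $r$.
\end{enumerate}
\end{cor}

Comparing $N$ with $N-r$, we also recover the level--rank duality $\tau_{N,r}(M)=\overline{\tau_{r-N,r}(M)}$ for homology spheres \cite{KoTa}.

\begin{rem}\label{rem-ring}{\rm
The ring proposed in \cite{Oh} for the interpolating invariant is
\[
\varprojlim_n\ \Hab[a]\big/\bigl((a-q)(a-q^2)\cdots(a-q^n)\bigr).
\]
For an element of this ring, the coefficient of $q-1$ in the value at $a=q^N$ is an affine function of $N$. For $J_M^N$, this coefficient is a non-zero constant times $N(N^2-1)$ times the Casson invariant of $M$ \cite{LMO,KLO,HaLe}. So no interpolation exists in that ring when the Casson invariant is non-zero, and denominators such as those of the $B_j$ have to be allowed. \hfill$\triangle$}
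\end{rem}

\end{document}
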